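\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathbf I}
\newcommand{\M}{\mathbf M}
\newcommand{\hh}{\mathbf h}
\newcommand{\BB}{\mathbb B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\CAT}{\operatorname{CAT}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ct}{ct}
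\DeclareMathOperator{\md}{md}

\title{Sharp filling inequalities in CAT($\kappa$) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every real $\kappa$ we prove the sharp filling inequality for integral cycles of any dimension in complete CAT($\kappa$) spaces. Equality holds only for boundaries of isometrically embedded model balls. For $\kappa>0$ the inequality holds below the mass of a great sphere, and we describe what happens at that mass. This extends the theorems of OpenAI and Lytchak for $\kappa=0$ and answers a question of Lytchak.
\end{abstract}

\section{Introduction}

\subsection{Results}
We compare fillings in a complete $\CAT(\kappa)$ space $Y$ with balls in the simply connected space form $M_\kappa^{n+1}$. The space need not be proper, and cycles need not have compact support. We write $\I_n(Y)$ for the integral $n$-currents of Ambrosio--Kirchheim \cite{AK}, $\M$ for the mass, and
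\[
 V(A)=\inf\{\M(B):B\in\I_{n+1}(Y),\ \partial B=A\}\in[0,\infty]
\]
for the filling volume of a cycle $A\in\I_n(Y)$.

Let $s_n$ be the volume of the unit $n$-sphere. Put $\varpi=\pi/\sqrt\kappa$ and $m_\kappa=s_n\kappa^{-n/2}$ if $\kappa>0$, and $\varpi=m_\kappa=\infty$ otherwise. For finite $R\le\varpi/2$ let $\BB(R)\subset M_\kappa^{n+1}$ be a closed ball of radius $R$. Its volume is a function $\Phi_\kappa$ of the area of its boundary, namely
\begin{equation}\label{eq:Phi}
 \Phi_\kappa(t)=\frac1n\int_0^t\frac{d\tau}{\sqrt{(s_n/\tau)^{2/n}-\kappa}}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $\kappa\in\R$ and $n\ge1$. In a complete $\CAT(\kappa)$ space $Y$, each cycle $A\in\I_n(Y)$ with $\M(A)<m_\kappa$ is the boundary of some $B\in\I_{n+1}(Y)$ with $\M(B)\le\Phi_\kappa(\M(A))$. In particular,
\begin{equation}\label{eq:main}
 V(A)\le\Phi_\kappa(\M(A)).
\end{equation}
\end{theorem}

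For $\kappa\le0$ there is no restriction on the mass. For $\kappa<0$ and $t>0$, the number $\Phi_\kappa(t)$ is smaller than both the Euclidean bound $\Phi_0(t)$ and the linear bound $t/(n\sqrt{-\kappa})$. The extremal cycles are described next. Isometric embeddings are always meant to preserve distances.

\begin{theorem}\label{thm:rigidity}
In Theorem~\ref{thm:main} let $A\neq0$. Then \eqref{eq:main} is an equality exactly when $A=\iota_\#\partial\cur{\BB(R)}$ for some $0<R<\varpi/2$ and some isometric embedding $\iota:\BB(R)\to Y$.
\end{theorem}

For $\kappa>0$ the mass restriction is optimal, since the fundamental cycle of the round sphere $M^n_\kappa=\partial\BB(\varpi/2)$ has mass $m_\kappa$ and does not bound in $M^n_\kappa$. At the critical mass this is the only obstruction.

\begin{theorem}\label{thm:critical}
Let $\kappa>0$, $n\ge1$, let $Y$ be a complete $\CAT(\kappa)$ space, and let $A\in\I_n(Y)$ be a cycle with $\M(A)=m_\kappa$. Exactly one of the following holds.
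\begin{enumerate}
\item $V(A)<\Phi_\kappa(m_\kappa)=\frac12\vol(M_\kappa^{n+1})$.
\item $A=\iota_\#\cur{M_\kappa^n}$ for an isometric embedding $\iota:M_\kappa^n\to Y$.
\end{enumerate}
In the second case, any filling of $A$ of mass $\Phi_\kappa(m_\kappa)$ is an isometrically embedded hemisphere.
\end{theorem}

\subsection{History}
The closest earlier work is the case $\kappa=0$. OpenAI \cite{OAI} proved it for compactly supported cycles of dimension $n\ge2$ in proper spaces. Lytchak \cite{Lyt} simplified the proof, obtained Theorems~\ref{thm:main} and~\ref{thm:rigidity} for $\kappa=0$ in full, and asked whether they extend to $\kappa\ne0$. Our argument is built on his. Earlier results in arbitrary codimension include:
\begin{itemize}
\item Reshetnyak's majorization theorem \cite{Res}, which gives \eqref{eq:main} for $n=1$;
\item Almgren's sharp inequality in $\R^N$, with its equality case \cite{Alm};
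\item the non-sharp inequalities of Gromov \cite{Gro} and Wenger \cite{Wen};
\item Schulze's sharp inequality and rigidity for $n=2$ in Cartan--Hadamard manifolds of curvature at most $\kappa\le0$ \cite{Sch}.
\end{itemize}

For domains in Cartan--Hadamard manifolds, \eqref{eq:main} is the generalized Cartan--Hadamard conjecture. After results in low dimensions, among them \cite{Cro,Kle,CGW}, it was proved for all $\kappa\le0$ in \cite{OAI2}. Rigidity for $\kappa<0$, and the extension to domains in spaces with two-sided curvature bounds, are due to Agnoletto, Da Silva, Nardulli and Resende \cite{ADNR}. For domains under a positive curvature bound, see Morgan--Johnson \cite{MJ} for small volumes and Kloeckner--Kuperberg \cite{KK} for dimensions two and four.

Sharp Sobolev inequalities with the potential $|H|^2+\kappa$, where $H$ is the normalized mean curvature, are known for submanifolds of space forms \cite{CM} and of Cartan--Hadamard manifolds \cite{OAI2,ChMa}. They contain smooth versions of the mass bound in Proposition~\ref{prop:mass} below. Their proofs use coordinate functions of maps from the ambient manifold to a round sphere, which we do not have in a general $\CAT(\kappa)$ space.

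\subsection{Main steps}
For a cycle $A\in\I_n(Y)$, let $\hh(A)\in[0,\infty]$ be the infimum of all $h>0$ for which there is $\delta>0$ such that
\begin{equation}\label{eq:slope}
 \M(A)-\M(B)\le nh\,V(A-B)\quad\text{for all cycles $B\in\I_n(Y)$ with }V(A-B)<\delta.
\end{equation}
This number plays the role of the maximal mean curvature. All three theorems come from the following version of Almgren's comparison between mean curvature and area.

\begin{proposition}\label{prop:mass}
Let $Y$ be a complete $\CAT(\kappa)$ space, $n\ge1$, and $A\in\I_n(Y)$ a nonzero cycle. If $\hh(A)\le h<\infty$ and $h^2+\kappa>0$, then
\[
 \M(A)\ge s_n(h^2+\kappa)^{-n/2}.
\]
If equality holds, then $A=\iota_\#\partial\cur{\BB(R)}$ for some $R\le\varpi/2$ and an isometric embedding $\iota:\partial\BB(R)\to Y$. Here $\partial\BB(R)$ carries the distance restricted from $M_\kappa^{n+1}$.
\end{proposition}

Section~\ref{sec:ekeland} derives \eqref{eq:main} from this proposition with Ekeland's principle, as in \cite{Lyt}. Sections~\ref{sec:setting} and~\ref{sec:radial} give compactness of the support and a first variation inequality for radial deformations. When written in terms of a chordal distance $\rho$, this inequality has a quadratic consequence involving only $h^2+\kappa$. This reflects the conformal invariance used in \cite{CM,OAI2}. The cases $n\le2$ follow in Section~\ref{sec:low}.

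For $n\ge3$, the method of \cite{OAI,Lyt} takes a minimizer $v$ of a Yamabe quotient, selects a center by a variance estimate, and concentrates $v$ at this center along a family with a monotone quantity. The family and the computation in Section~\ref{sec:monotone} are taken from these papers. Three parts of our proof are different.

First, the variance estimate needs the full first variation inequality, which does depend on $\kappa$. We prove it in Section~\ref{sec:variance}. For $\kappa<0$ we combine two radial variations with a weighted test of the Yamabe inequality. For $\kappa>0$ we take the barycenter in the Euclidean cone over $Y$.

Second, we do not construct a minimizer. Section~\ref{sec:sub} obtains bounded, almost minimizing \emph{subsolutions} as limits of decreasing sequences, and a reverse H\"older inequality shows that these suffice. As a result we need no induction on $n$, no almost sharp Sobolev inequality and no compact embedding.

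Third, the rigidity proof in \cite{Lyt} rests on recognizing flat convex hulls. In Section~\ref{sec:rigidity} we show instead that $1-\rho^2/2$ is, up to a factor, the reproducing kernel of a space of eigenfunctions of dimension at most $n+1$. This identifies the extremal cycle for all $\kappa$ and $n$ at once.

\section{Notation and preliminaries}\label{sec:prelim}

We use the definition of $\CAT(\kappa)$ in \cite{BH}: points at distance less than $\varpi$ are joined by geodesics, and triangles of perimeter less than $2\varpi$ satisfy the comparison inequality. For $\kappa>0$ we replace $d$ by $\min\{d,\varpi\}$. This preserves completeness and the $\CAT(\kappa)$ condition. Distances below $\varpi$ are unchanged, so integral currents, their masses, and the isometric embeddings in our statements are unaffected.

Let $\sn$ solve $\sn''+\kappa\sn=0$ with $\sn(0)=0$, $\sn'(0)=1$. Put $\cs=\sn'$, $\ct=\cs/\sn$ and $\md(t)=\int_0^t\sn$. Then
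\[
 \cs=1-\kappa\md,\qquad \sn^2=2\md-\kappa\md^2,\qquad \ct^2+\kappa=\sn^{-2},
\]
and $\partial\BB(R)$ has area $s_n\sn(R)^n$. If two sides $r,r'$ of a triangle in $M_\kappa^2$ enclose the angle $\vartheta$, the third side $\ell$ satisfies
\begin{equation}\label{eq:cosine}
 \md(\ell)=\md(r-r')+\sn(r)\sn(r')(1-\cos\vartheta).
\end{equation}
On $Y\times Y$ we define
\[
 w=\md\circ\, d,\qquad \rho=\sqrt{2w}=2\sn(d/2).
\]
Both are strictly increasing functions of $d$, and $\rho/d\to1$ as $d\to0$. We write $w_y=w(y,\cdot)$ and $\rho_y=\rho(y,\cdot)$.

For $\kappa>0$ let $\widehat Y$ be the cone of pairs $(t,y)$, $t\ge0$, with
\begin{equation}\label{eq:cone}
 \hat d\bigl((t,y),(t',y')\bigr)^2=(t-t')^2/\kappa+tt'\rho(y,y')^2 .
\end{equation}
It is a complete $\CAT(0)$ space by Berestovskii's theorem \cite[II.3.14]{BH}. It contains $(Y,\rho)$ as the subset $\{t=1\}$, and $\frac2\pi d\le\rho\le d$.

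\begin{lemma}\label{lem:small}
For $j\ge1$ there are $b_j,C_j>0$, depending only on $j$ and $\kappa$, such that $V(T)\le C_j\M(T)^{1+1/j}$ for all cycles $T\in\I_j(Y)$ with $\M(T)\le b_j$.
\end{lemma}

\begin{proof}
In complete $\CAT(0)$ spaces this holds without a mass restriction \cite[Corollary~1.4]{Wen}, which covers $\kappa\le0$. For $\kappa>0$ it gives a filling $S$ of $T$ in $\widehat Y$ with $\M(S)\le C\M(T)^{1+1/j}$. Slice $S$ at a level $t_0\in(\frac12,1)$ where the slice is integral and has mass at most $C\M(S)$. Push $S\llcorner\{t>t_0\}$ to $Y$ by the Lipschitz map $(t,y)\mapsto y$. We obtain $T=\partial S_1+T_1$ in $Y$, with
\[
 \M(S_1)+\M(T_1)\le C'\M(T)^{1+1/j}.
\]
If $b_j$ is small, then $\M(T_1)\le\M(T)/2$, and we repeat the construction with $T_1$. The series $\sum S_i$ and the series of its boundaries converge in mass. Its sum is the required filling.
\end{proof}

We next recall the structure of a cycle $A\in\I_n(Y)$. As usual, its mass measure $\mu=\|A\|$ is taken to be concentrated on a $\sigma$-compact set.

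A Lipschitz map $\phi$ from a Borel set $E\subset\R^j$ to $Y$ has a metric differential almost everywhere \cite{Kir}. This seminorm is Euclidean. Indeed, $d$ for $\kappa\le0$, and $\rho$ for $\kappa>0$, satisfies the $\CAT(0)$ quadrilateral inequality. At density points this gives $\|\xi+\zeta\|^2+\|\xi-\zeta\|^2\le2\|\xi\|^2+2\|\zeta\|^2$ for all $\xi,\zeta$, which forces the parallelogram law. Let $\mathbf J\phi$ be the square root of the determinant of the resulting quadratic form. Hadamard's inequality gives
\begin{equation}\label{eq:area}
 \M(\phi_\#\cur\theta)\le\int_E|\theta|\,\mathbf J\phi\qquad(\theta\in L^1(E)).
\end{equation}

By \cite[Theorems~4.5 and~9.5]{AK}, we have $A=\sum_i(\phi_i)_\#\cur{\theta_i}$, with bi-Lipschitz charts $\phi_i$ having disjoint images and nonzero integer multiplicities $\theta_i$. Moreover, $\mu=\sum_i(\phi_i)_\#(|\theta_i|\,\mathbf J\phi_i\,\mathcal L^n)$. Thus $\mu$ is Hausdorff measure on a rectifiable set, with multiplicity at least one. Let $\omega_n$ be the volume of the unit ball of $\R^n$. Kirchheim's density theorem \cite[Theorem~9]{Kir} shows that, for each Borel set $E\subset Y$,
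\begin{equation}\label{eq:density}
 \liminf_{r\downarrow0}\frac{\mu(E\cap\{\rho_y\le r\})}{\omega_nr^n}\ge1\qquad\text{for $\mu$-almost every }y\in E.
\end{equation}

For $x=\phi_i(z)$, let $T_xA$ be $\R^n$ with the inner product given by the metric differential at $z$, oriented by the sign of $\theta_i(z)$. A Lipschitz function $u$ has a gradient $Du(x)\in T_xA$ almost everywhere, with $|Du|\le\Lip(u)$, and
\begin{equation}\label{eq:rep}
 A(b,\pi_1,\dots,\pi_n)=\int b\,\det(D\pi_1,\dots,D\pi_n)\,d\mu .
\end{equation}
By the slicing theorem \cite[Theorems~5.6 and~5.7]{AK} and \eqref{eq:rep}, the current $A\llcorner\{u>t\}$ is integral for almost every $t$, and
\begin{equation}\label{eq:coarea}
 \int_{t_1}^{t_2}\M\bigl(\partial(A\llcorner\{u>t\})\bigr)\,dt\le\int_{\{t_1<u<t_2\}}|Du|\,d\mu .
\end{equation}

\section{Reduction by Ekeland's principle}\label{sec:ekeland}

We abbreviate $\Phi=\Phi_\kappa$.

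\begin{lemma}\label{lem:linear}
Let $A\in\I_n(Y)$ be a cycle of mass $s_n\sn(R)^n$, where $0<R\le\varpi/2$, and let $c\ge1$. Suppose that
\begin{equation}\label{eq:extremal}
 c\bigl(\Phi(\M(A))-\Phi(\M(B))\bigr)\le V(A-B)
\end{equation}
for all cycles $B$ with $\M(B)<\M(A)$. Then $\hh(A)\le\ct(R)/c$.
\end{lemma}

\begin{proof}
The increasing function $\Phi^{-1}$ has left derivative $n\ct(R)$ at $\Phi(\M(A))$. If $\M(B)<\M(A)$ and $\tau=V(A-B)$ is small, then
\[
 \M(B)\ge\Phi^{-1}\bigl(\Phi(\M(A))-\tau/c\bigr)=\M(A)-n\ct(R)\,\tau/c+o(\tau).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:reduction}
The inequality in Proposition~\ref{prop:mass} implies \eqref{eq:main}.
\end{lemma}

\begin{proof}
Suppose that a cycle $T$ has mass $t<m_\kappa$ and that $c\,\Phi(t)<V(T)\le\infty$ for some $c>1$. Let $\mathcal Z$ be the set of integral $n$-cycles $B$ with $\M(B)\le t$ and $V(B-T)<\infty$, with the distance $V(B-B')$. Convergence for this distance implies weak convergence. Hence it is a metric, and $\M$ is lower semicontinuous.

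The space $\mathcal Z$ is complete. Indeed, a Cauchy sequence has a subsequence with $B_{i+1}-B_i=\partial S_i$ and $\sum\M(S_i)<\infty$. The partial sums of $\sum S_i$ have boundary mass at most $2t$, so the sum $S$ is integral by the closure theorem \cite[Theorem~8.5]{AK}. The sequence converges to $B_1+\partial S\in\mathcal Z$.

Ekeland's principle \cite{Eke} for the function $F=c\,\Phi\circ\M$ gives $A\in\mathcal Z$ with
\[
 F(A)+V(A-T)\le F(T),\qquad F(A)\le F(B)+V(A-B)\quad(B\in\mathcal Z).
\]
Since $F(T)<V(T)$, we have $A\ne0$. Condition \eqref{eq:extremal} holds, because a cycle $B\notin\mathcal Z$ with $\M(B)<\M(A)$ has $V(A-B)=\infty$.

Write $\M(A)=s_n\sn(R)^n$ with $R<\varpi/2$. Then $\hh(A)<\ct(R)$ by Lemma~\ref{lem:linear}. Proposition~\ref{prop:mass}, with $h$ slightly smaller than $\ct(R)$, gives $\M(A)>s_n(\ct(R)^2+\kappa)^{-n/2}=\M(A)$, which is absurd.
\end{proof}

\section{The setting and compactness of the support}\label{sec:setting}

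Proposition~\ref{prop:mass} is invariant under scaling. From here to Subsection~\ref{sub:sphere}, $A\in\I_n(Y)$ is a nonzero cycle with
\begin{equation}\label{eq:normal}
 \hh(A)\le h,\qquad h^2+\kappa=1 .
\end{equation}
We put $\mu=\|A\|$, $K=\spt A$ and $m=\M(A)$. The goal is $m\ge s_n$.

\begin{lemma}\label{lem:compact}
Let $n\ge2$. There are $b,c>0$ such that
\begin{equation}\label{eq:iso}
 \M(\partial(A\llcorner E))\ge c\,\mu(E)^{(n-1)/n}
\end{equation}
whenever $\mu(E)\le b$ and $A\llcorner E$ is integral. Moreover, $K$ is compact.
\end{lemma}

\begin{proof}
Fix $c>0$ with $C_{n-1}c^{n/(n-1)}\le\frac12$. Suppose that $U=A\llcorner E$ violates \eqref{eq:iso} and that $a=\mu(E)>0$ is small. By Lemma~\ref{lem:small}, $\partial U$ has a filling $S$ with $\M(S)\le a/2$. The cycle $B=A-U+S$ has mass at most $m-a/2$, and $V(A-B)\le C_n(2a)^{1+1/n}$ by the same lemma. Now \eqref{eq:slope}, with $h+1$ in place of $h$, gives
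\[
 a/2\le n(h+1)C_n(2a)^{1+1/n}.
\]
This fails for small $a$, which proves \eqref{eq:iso}.

For $x\in K$, the function $a(r)=\mu(B(x,r))$ is positive and nondecreasing. By \eqref{eq:coarea} and \eqref{eq:iso}, we have $a'\ge c\,a^{(n-1)/n}$ almost everywhere on $\{a\le b\}$. Hence $a(r)\ge\min\{b,(cr/n)^n\}$. As $\mu$ is finite, the closed set $K$ is totally bounded.
\end{proof}

\section{Radial deformations}\label{sec:radial}

In this section $n\ge1$ and $K$ is assumed compact. Fix $y\in Y$ and write $r=d(y,\cdot)$, $w=w_y$, $\rho=\rho_y$. Put
\begin{equation}\label{eq:N}
 N=\sn(r)\sqrt{1-|Dr|^2},\qquad\text{so that}\qquad |Dw|^2+N^2=2w-\kappa w^2 .
\end{equation}
For Lipschitz functions $g$ on $K$ define
\begin{align}
 \cR_y(g)&=\int\Bigl(n(hN+\kappa w-1)\,g-\ip{Dw}{Dg}\Bigr)\,d\mu,\label{eq:R}\\
 \cD_y(g)&=\int\Bigl(n\bigl(\tfrac14\rho^2-|D\rho|^2\bigr)g-\rho\ip{D\rho}{Dg}\Bigr)\,d\mu.\label{eq:D}
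\end{align}
We have $Dw=\rho D\rho$ and $N^2/\rho^2=1-\kappa w/2-|D\rho|^2$. Together with $h^2+\kappa=1$ this gives the following identity, which already holds for the integrands:
\begin{equation}\label{eq:square}
 \cD_y(g)=\cR_y(g)+n\int g\,\sigma^2\,d\mu,\qquad \sigma=\frac{N-hw}{\rho}.
\end{equation}

\begin{proposition}\label{prop:radial}
For every Lipschitz $g\ge0$ we have $0\le\cR_y(g)\le\cD_y(g)$.
\end{proposition}

\begin{proof}
Only the first inequality needs proof. If $\kappa>0$, assume at first that $g=0$ on $\{r>\varpi-2\varepsilon\}$ for some $\varepsilon>0$. For small $t\ge0$ and $x\in K$ put
\[
 s(t,x)=r(x)-t\,g(x)\sn r(x)\in[0,r(x)].
\]
Let $F(t,x)=F_t(x)$ be the point of the geodesic $[y,x]$ at distance $s(t,x)$ from $y$, with $F(t,x)=x$ if $r(x)=\varpi$. The function $\alpha=\sn(s)/\sn(r)$ extends continuously to the zeros of $\sn r$, and $\alpha=1-tg\cs r+O(t^2)$ uniformly on $K$.

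Let $x,x'$ be nearby points of $\{r<\varpi-\varepsilon\}$, and use primes for values at $(t',x')$. The triangle $y,x,x'$ has perimeter less than $2\varpi$. Comparison and two applications of \eqref{eq:cosine} give
\[
 \md d\bigl(F(t,x),F(t',x')\bigr)\le\md(s-s')+\alpha\alpha'\bigl(\md d(x,x')-\md(r-r')\bigr).
\]
On $\{r>\varpi-2\varepsilon\}$ we have $F(t,x)=x$. So $F$ is locally Lipschitz, and hence Lipschitz. Pass to the limit at density points of the charts, using $\md(\ell)\sim\ell^2/2$. This shows that the squared metric differential of $F$ is almost everywhere bounded by the quadratic form
\[
 q_t(\tau,\xi)=\bigl(\ip{Dr-tD(g\sn r)}{\xi}-\tau g\sn r\bigr)^2+\alpha^2\bigl(|\xi|^2-\ip{Dr}{\xi}^2\bigr)
\]
on $\R\oplus T_xA$. In the same way, for each fixed $t$, that of $F_t$ is bounded by $q_t(0,\cdot)$.

Since $\tau$ occurs only in the first square,
\[
 \sqrt{\det q_t}=g\sn(r)\,\alpha^n\sqrt{1-|Dr|^2}=gN+O(t).
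\]
Since $q_0(0,\xi)=|\xi|^2$, taking half the trace of the $t$-derivative gives
\begin{align*}
 \sqrt{\det q_t(0,\cdot)}&=1-t\bigl(\ip{Dr}{D(g\sn r)}+g\cs(r)(n-|Dr|^2)\bigr)+O(t^2)\\
 &=1-t\bigl(n(1-\kappa w)g+\ip{Dw}{Dg}\bigr)+O(t^2).
\end{align*}
Both remainders are uniform.

The integral current $F_\#(\cur{0,t}\times A)$ has boundary $B_t-A$, where $B_t=(F_t)_\#A$; see \cite[Section~2.3]{Wen}. Applying \eqref{eq:area} in the charts, we find
\begin{align*}
 V(A-B_t)&\le t\int gN\,d\mu+O(t^2),\\
 \M(A)-\M(B_t)&\ge t\int\bigl(n(1-\kappa w)g+\ip{Dw}{Dg}\bigr)d\mu-O(t^2).
\end{align*}
Insert these bounds in \eqref{eq:slope} for some $h'>h$, divide by $t$, and let $t\downarrow0$ and then $h'\downarrow h$. The result is $\cR_y(g)\ge0$.

For $\kappa>0$ and general $g$, apply this to $g\chi_\varepsilon(r)$, where $\chi_\varepsilon$ decreases linearly from $1$ to $0$ on $[\varpi-3\varepsilon,\varpi-2\varepsilon]$. On the corresponding annulus $|Dw|\le3\varepsilon$, and its measure tends to zero. So the term containing $\chi'_\varepsilon$ vanishes in the limit, and the part of \eqref{eq:R} over $\{r<\varpi\}$ is nonnegative. On $\{r=\varpi\}$ we have $N=0$, $Dw=0$ and $\kappa w=2$, so the integrand there is $ng\ge0$.
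\end{proof}

Sections~\ref{sec:low}--\ref{sec:concentration} prove the following statement.

\begin{proposition}\label{prop:analytic}
Every nonzero cycle satisfying \eqref{eq:normal} has $m\ge s_n$. If $m=s_n$, then $K$ is compact and $\cD_y(1)=0$ for $\mu$-almost every $y$.
\end{proposition}

\section{Dimensions 1 and 2}\label{sec:low}

Let $n=1$. By \cite[Theorem~5.3]{BDP}, $A=\sum A_i$ with $\M(A)=\sum\M(A_i)$, where each $A_i\neq0$ is given by an injective Lipschitz loop. For a cycle $B_1$ and $B=A-A_1+B_1$ we have $\M(A_1)-\M(B_1)\le\M(A)-\M(B)$. Hence $\hh(A_1)\le h$, and Proposition~\ref{prop:radial} applies to $A_1$.

Parametrize this loop by arclength on $[0,L]$, starting from any of its points $y$. The function $\rho_y$ vanishes exactly at the two endpoints. By Wirtinger's inequality,
\[
 0\le\cD_y(1)=\int_0^L\Bigl(\frac{\rho_y^2}4-(\rho_y')^2\Bigr)\le\Bigl(\frac14-\frac{\pi^2}{L^2}\Bigr)\int_0^L\rho_y^2 .
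\]
Thus $m\ge L\ge2\pi$. If $m=2\pi$, then $A=A_1$ and $\cD_y(1)=0$ for all $y\in K$.

Let $n=2$, and let $y$ satisfy \eqref{eq:density} with $E=K$. As in \cite{Sch,OAI,Lyt}, we test with a truncated inverse square, here $g_\varepsilon=\max\{\rho,\varepsilon\}^{-2}$. On $\{\rho>\varepsilon\}$ the integrand of $\cD_y(g_\varepsilon)$ equals $\frac12$. On $\{\rho\le\varepsilon\}$ the integrand of $\cR_y(g_\varepsilon)$ equals $-2\varepsilon^{-2}(1+O(\varepsilon))$. The pointwise form of \eqref{eq:square} therefore gives
\[
 0\le\cR_y(g_\varepsilon)+2\int_{\{\rho>\varepsilon\}}g_\varepsilon\sigma^2\,d\mu
 \le\frac m2-\bigl(2-O(\varepsilon)\bigr)\frac{\mu\{\rho\le\varepsilon\}}{\varepsilon^2}.
\]
The upper limit of the right side is at most $m/2-2\pi$, so $m\ge4\pi$.

If $m=4\pi$, both nonnegative terms in the middle tend to zero. The functions $g_\varepsilon$, $\varepsilon<1$, have a common positive lower bound on $K$. Hence $\cR_y(1)=0$ and $\sigma=0$ almost everywhere, so $\cD_y(1)=0$. This proves Proposition~\ref{prop:analytic} for $n\le2$.

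\section{Sobolev functions on the cycle}\label{sec:sobolev}

In Sections~\ref{sec:sobolev}--\ref{sec:concentration} we assume $n\ge3$ and put
\[
 k=\frac{n-2}2,\qquad p=\frac nk=\frac{2n}{n-2},\qquad \beta=\frac1{k(k+1)}=\frac4{n(n-2)} .
\]
Unless another measure is indicated, norms refer to $\mu$.

The operator $D$ on $\Lip(K)$ is closable in $L^2$. To see this, let $u_j\to0$ and $Du_j\to\xi$ in $L^2$. Since $\partial A=0$, we have $A(b,u_j,\pi_2,\dots,\pi_n)=-A(u_j,b,\pi_2,\dots,\pi_n)\to0$ for all Lipschitz $b,\pi_i$. By \eqref{eq:rep}, $\det(\xi,D\pi_2,\dots,D\pi_n)=0$ almost everywhere. Taking for the $\pi_i$ Lipschitz extensions of chart coordinates gives $\xi=0$.

Let $\cS\subset L^2$ be the domain of the closure of $D$, and let $\cS_b=\cS\cap L^\infty$. Then $\cS$ is a Hilbert space for the inner product
\[
 Q(u,\psi)=\int\bigl(\beta\ip{Du}{D\psi}+u\psi\bigr)\,d\mu,\qquad Q(u)=Q(u,u).
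\]
We use the usual consequences of closedness. A $C^1$ function of finitely many elements of $\cS_b$ lies in $\cS_b$ and obeys the chain rule. We have $Du=0$ almost everywhere on $\{u=0\}$. A sequence bounded in $\cS$ and convergent in $L^2$ converges weakly in $\cS$.

In particular, a nonnegative $g\in\cS$ is the weak limit of the positive parts of its Lipschitz approximations. Since $\cR_y$ and $\cD_y$ are bounded linear functionals on $\cS$, Proposition~\ref{prop:radial} holds for all nonnegative $g\in\cS$.

Define $W_0\ge0$ by
\[
 W_0^{2/n}=\inf\bigl\{Q(u)/\|u\|_p^2:\ 0\ne u\in\Lip(K)\bigr\}.
\]

\begin{lemma}\label{lem:sobolev}
We have $0<W_0\le m$, and
\begin{equation}\label{eq:sobolev}
 Q(u)\ge W_0^{2/n}\|u\|_p^2\qquad(u\in\cS).
\end{equation}
\end{lemma}

\begin{proof}
The function $u=1$ gives $W_0\le m$, and \eqref{eq:sobolev} follows by density and Fatou's lemma. Let $u\ge0$ be Lipschitz and put $t_0=\|u\|_1/b$, with $b$ from Lemma~\ref{lem:compact}. Then $\mu\{u>t\}\le b$ for $t>t_0$. Minkowski's inequality, \eqref{eq:iso} and \eqref{eq:coarea} give
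\[
 \|u\|_{n/(n-1)}\le\int_0^\infty\mu\{u>t\}^{(n-1)/n}dt\le t_0m^{(n-1)/n}+c^{-1}\|Du\|_1 .
\]
Applying this to $|u|^{2(n-1)/(n-2)}$ and using Cauchy--Schwarz, we get $\|u\|_p\le C(\|u\|_2+\|Du\|_2)$ for all Lipschitz $u$. Hence $W_0>0$.
\end{proof}

We shall prove that $W_0\ge s_n$.

\section{Normalized subsolutions and test functions}\label{sec:sub}

A \emph{subsolution} is a nonnegative function $0\neq v\in\cS_b$ such that
\begin{equation}\label{eq:sub}
 Q(v,\psi)\le\int v^{p-1}\psi\,d\mu
\end{equation}
for every $\psi\in\cS_b$ with $0\le\psi\le Cv$ for some constant $C$. Its \emph{weight} is $W=\int v^p\,d\mu$. The next proof is an ordering argument in the spirit of Brezis and Browder \cite{BB}.

\begin{proposition}\label{prop:sub}
For every $\varepsilon>0$ there is a subsolution of weight $W\le(1+\varepsilon)W_0$.
\end{proposition}

\begin{proof}
Let $\delta>0$ and $q=2(1+\delta)$. Choose a nonzero Lipschitz function $u_0\ge0$ with $Q(u_0)\le(1+\delta)W_0^{2/n}\|u_0\|_p^2$, and put $F(u)=Q(u)/\|u\|_p^q$. Given $u_j$, let $\mathcal C_j$ be the set of nonzero $u\in\cS_b$ with $0\le u\le u_j$. Choose $u_{j+1}\in\mathcal C_j$ with
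\[
 F(u_{j+1})\le\min\Bigl\{F(u_j),\ \inf_{\mathcal C_j}F+2^{-j}\Bigr\}.
\]
The sequence decreases to a bounded function $v$, and converges to it in $L^2$ and $L^p$. By \eqref{eq:sobolev},
\[
 W_0^{2/n}\|u_j\|_p^{2-q}\le F(u_j)\le F(u_0).
\]
As $q>2$, this shows that $v\ne0$. The energies $Q(u_j)\le F(u_0)\|u_0\|_p^q$ are bounded, so $v\in\cS_b$ and $F(v)\le\lim F(u_j)$.

Every nonzero $u\in\cS_b$ with $0\le u\le v$ lies in all the sets $\mathcal C_j$, so $F(v)\le F(u)$. Take $u=v-t\psi$ with $\psi$ as in \eqref{eq:sub}, and differentiate at $t=0^+$. We obtain
\[
 Q(v,\psi)\le\lambda\int v^{p-1}\psi\,d\mu,\qquad\lambda=\frac q2\,\frac{Q(v)}{\|v\|_p^p}.
\]
Also $F(v)\le F(u_0)$ and $\|v\|_p\le\|u_0\|_p$, so $Q(v)/\|v\|_p^2\le(1+\delta)W_0^{2/n}$.

Multiply $v$ by the constant which makes $\lambda=1$. It becomes a subsolution, with
\[
 W^{2/n}=\frac{W}{\|v\|_p^2}=\frac q2\,\frac{Q(v)}{\|v\|_p^2}\le(1+\delta)^2W_0^{2/n}.
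\]
It remains to choose $\delta$ small.
\end{proof}

Fix a subsolution $v$ of weight $W\le2W_0$, and a bounded nonnegative Borel representative of it. Put
\[
 f=v^{1/k},\qquad d\nu=W^{-1}f^n\,d\mu,\qquad d\eta=f^{n+1}\,d\mu .
\]
Then $v^2=f^{n-2}$, $v^p=f^n$, and $\nu$ is a probability measure. Let $X=Dv/(kv)$ on $\{v>0\}$ and $X=0$ elsewhere. For $j\ge k$ we have $f^j\in\cS_b$ and $D(f^j)=jf^jX$.

We record three consequences of \eqref{eq:sub} and Proposition~\ref{prop:radial}. First, testing \eqref{eq:sub} with $\psi=f^{k+1}L$, for a Lipschitz function $L\ge0$, gives
\begin{equation}\label{eq:testL}
 \int f^{n-1}\Bigl((1+|X|^2)L+\frac2n\ip X{DL}\Bigr)d\mu\le\int L\,d\eta .
\end{equation}
Second, for any center $y\in Y$ and $j\in\{n-1,n\}$,
\begin{equation}\label{eq:testR}
 0\le\frac1n\cR_y(f^j)=\int f^j\Bigl(hN+\kappa w-1-\frac jn\ip X{Dw}\Bigr)d\mu .
\end{equation}

Third, let $\varphi$ be a smooth function of $\sqrt f$ and $\rho_y$. We do not claim that $\varphi\in\cS$. We define $D\varphi$ on $\{v>0\}$ by the chain rule, with $Df=fX$, and set it to zero elsewhere. The products $v\varphi$ and $v\varphi^2$ are $C^1$ functions of $(v,\rho_y)$ up to $v=0$, so they do lie in $\cS_b$. Almost everywhere,
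\[
 |D(v\varphi)|^2=\ip{Dv}{D(v\varphi^2)}+v^2|D\varphi|^2 .
\]
Testing \eqref{eq:sub} with $v\varphi^2$ thus yields
\begin{equation}\label{eq:ground}
 Q(v\varphi)\le\int v^p\varphi^2\,d\mu+\beta\int v^2|D\varphi|^2\,d\mu .
\end{equation}

\section{The weighted variance estimate and the center}\label{sec:variance}

We need the following form of the variance inequality. For $\kappa=0$ see \cite{Stu}.

\begin{lemma}\label{lem:bary}
Let $\kappa\le0$, and let $\eta\neq0$ be any finite measure with compact support in a complete $\CAT(\kappa)$ space $Y$. There is $o\in Y$ with
\[
 \iint w\,d\eta\,d\eta\ge\int w_o\,d\eta\cdot\int(2-\kappa w_o)\,d\eta .
\]
\end{lemma}

\begin{proof}
Put $I(y)=\int w_y\,d\eta$. Along a unit speed geodesic segment, comparison bounds $w_x$ by the solution of $u''+\kappa u=1$ with the same boundary values. Hence $I$ is bounded by the solution of $u''+\kappa u=\eta(Y)$ with the same boundary values. In particular, the continuous function $I\ge0$ is strongly convex, so it has a minimum point $o$.

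On the geodesic from $o$ to $y$, the comparison solution is $u=I(o)\cs+u'(0)\sn+\eta(Y)\md$, and minimality forces $u'(0)\ge0$. Therefore
\[
 I(y)\ge I(o)\bigl(1-\kappa w_o(y)\bigr)+\eta(Y)\,w_o(y).
\]
Integration with respect to $\eta$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop:variance}
For every $\kappa$, the measure $d\eta=f^{n+1}d\mu$ satisfies $\iint\rho^2\,d\eta\,d\eta\ge2W^2$.
\end{proposition}

\begin{proof}
\emph{The case $\kappa\le0$.} Take as center the point $o$ of Lemma~\ref{lem:bary}. Write $w=w_o$ and put $L=2-\kappa w>0$. In $T_xA\oplus\R$ consider
\[
 U=(Dw,N),\qquad Z=(-X,h)+\frac\kappa LU .
\]
By \eqref{eq:N} and $h^2=1-\kappa$,
\begin{align*}
 |U|^2&=wL,\qquad \ip ZU=hN+\kappa w-\ip X{Dw},\\
 L|Z|^2&=(1+|X|^2)L+2\kappa\bigl(hN+\kappa w-1-\ip X{Dw}\bigr).
\end{align*}
Use \eqref{eq:testL} with this $L$, noting that $DL=-\kappa Dw$. Add to its left side the nonpositive number $\frac{2\kappa}n\cR_o(f^{n-1})$, written as in \eqref{eq:testR}. The coefficients of $\ip X{Dw}$ add up to $-2\kappa$, and we get
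\[
 \int f^{n-1}L|Z|^2\,d\mu\le\int L\,d\eta .
\]
For $j=n$, \eqref{eq:testR} says that $W\le\int f^n\ip ZU\,d\mu$. By Cauchy--Schwarz and Lemma~\ref{lem:bary},
\[
 W^2\le\int f^{n-1}L|Z|^2\,d\mu\cdot\int\frac{|U|^2}L\,d\eta
 \le\int L\,d\eta\cdot\int w_o\,d\eta\le\frac12\iint\rho^2\,d\eta\,d\eta .
\]

\emph{The case $\kappa>0$.} Apply Lemma~\ref{lem:bary} in the $\CAT(0)$ space $\widehat Y$. It gives a point $\hat o=(t,o)$, with $t\ge0$, such that
\[
 \frac12\iint\rho^2\,d\eta\,d\eta\ge\eta(K)\int\hat d(\hat o,\cdot)^2\,d\eta .
\]
Take $o\in Y$ as center, write $w=w_o$, and consider in $T_xA\oplus\R^2$
\[
 U=\Bigl(tDw,\ tN,\ \frac{1-t+t\kappa w}{\sqrt\kappa}\Bigr),\qquad Z=(-X,h,\sqrt\kappa).
\]
Then $|Z|^2=1+|X|^2$. By \eqref{eq:N} and \eqref{eq:cone}, $|U|^2=(1-t)^2/\kappa+2tw=\hat d(\hat o,\cdot)^2$. By \eqref{eq:testR},
\[
 \int f^n\ip ZU\,d\mu=W+\frac tn\cR_o(f^n)\ge W .
\]
Cauchy--Schwarz and \eqref{eq:testL} with $L=1$ give $W^2\le\eta(K)\int\hat d(\hat o,\cdot)^2\,d\eta$, as required.
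\end{proof}

For $y\in K$ put
\[
 z_y=f(y)\,f\,\rho_y^2 .
\]
Proposition~\ref{prop:variance} then reads
\begin{equation}\label{eq:mean}
 \iint z_y(x)\,d\nu(x)\,d\nu(y)\ge2 .
\end{equation}
We will let $v$ vary, so we must prevent the mean of $z_y$ from being carried by sets of very small measure. The next lemma does this.

\begin{lemma}\label{lem:reverse}
For every $y\in K$ we have $\|z_y\|_{L^{p/2}(\nu)}\le4\int z_y\,d\nu$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_y$. Take $L=\rho^2$ in \eqref{eq:testL}, and subtract from its left side
\[
 \frac4n\cD_y(f^{n-1})=\int f^{n-1}\Bigl(\rho^2-4|D\rho|^2-\frac{4(n-1)}n\rho\ip X{D\rho}\Bigr)d\mu\ge0 .
\]
This gives $\int f^{n-1}|\rho X+2D\rho|^2\,d\mu\le\int\rho^2\,d\eta$. In terms of $\varphi=\sqrt f\rho$, it says that $4\int v^2|D\varphi|^2d\mu\le\int v^p\varphi^2d\mu$. As $\beta\le4$, inequalities \eqref{eq:sobolev} and \eqref{eq:ground} imply
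\[
 W_0^{2/n}\,W^{2/p}\,\|\varphi^2\|_{L^{p/2}(\nu)}\le Q(v\varphi)\le2W\int\varphi^2\,d\nu .
\]
The claim follows from $1-2/p=2/n$, $W\le2W_0$ and $z_y=f(y)\varphi^2$.
\end{proof}

Let $G$ be the set of points $y\in K$ with $f(y)>0$ at which the density bound \eqref{eq:density} holds for $E=\{f>t\}$ and all rational $t\in(0,f(y))$. It has full $\nu$-measure. By \eqref{eq:mean} there is a center satisfying
\begin{equation}\label{eq:center}
 y\in G,\qquad\int z_y\,d\nu\ge2 .
\end{equation}

\section{Monotonicity of the energy}\label{sec:monotone}

Let $y\in G$ be arbitrary, and write $\rho=\rho_y$, $z=z_y$. Following \cite{OAI} and \cite[Section~11]{Lyt}, define for $a\ge0$
\[
 v_a=v(1+az)^{-k},\qquad E(a)=Q(v_a),\qquad J(a)=\Bigl(\frac{W_0}{E(a)}\Bigr)^{1/k},
\]
and put
\[
 P(a)=\int v_a^p\,d\mu=W\int(1+az)^{-n}\,d\nu .
\]
Both $v_a$ and $\partial_av_a$ are $C^1$ functions of $(v,\rho)$, depending continuously on $a$ in the $C^1$ norm on bounded sets. So $a\mapsto v_a$ is a $C^1$ curve in $\cS$, and $E$ and $J$ are positive $C^1$ functions. Inequality \eqref{eq:sobolev} for $v_a$ takes the form
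\begin{equation}\label{eq:PJ}
 P\le W_0J^{-n/2}=E/J .
\end{equation}

\begin{proposition}\label{prop:monotone}
Let $a>0$ and $g_a=af(y)f\rho\,v(1+az)^{-n/2}\in\cS_b$. Then
\begin{equation}\label{eq:ode}
 E(a)+\frac akE'(a)\le P(a)-\frac4n\cD_y(g_a^2).
\end{equation}
The function $(J(a)-1)/a$ is nondecreasing, and $\cD_y(g_a^2)=0$ wherever its derivative vanishes.
\end{proposition}

\begin{proof}
Put $g=g_a$ and $\varphi=(1+az)^{-n/2}$. Then $\rho g=azv\varphi=-\frac ak\partial_av_a$ and $v_a=v\varphi+\rho g$. Hence
\begin{equation}\label{eq:diff}
 E+\frac akE'=Q(v_a)-2Q(v_a,\rho g)=Q(v\varphi)-Q(\rho g).
\end{equation}
By \eqref{eq:ground},
\[
 Q(v\varphi)\le P+\beta\int v^2|D\varphi|^2\,d\mu .
\]
Expanding the squares, with $\beta((n-1)^2-1)=4$ and $2\beta(n-2)=8/n$, we also find
\[
 Q(\rho g)=\frac4n\cD_y(g^2)+\beta\int\bigl|D(\rho g)+(n-2)gD\rho\bigr|^2\,d\mu .
\]
The last integrals in these two formulas agree. Indeed, both integrands vanish almost everywhere on $\{v=0\}$. On $\{v>0\}$ we have
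\[
 Dv=kvX,\qquad Dz=zX+2f(y)f\rho D\rho,\qquad (1+az)D\varphi=-(k+1)a\varphi Dz .
\]
The first two identities give $az\varphi Dv+(n-2)gD\rho=kav\varphi Dz$. Therefore
\[
 D(\rho g)+(n-2)gD\rho=(k+1)av\varphi Dz+azvD\varphi=-vD\varphi .
\]
Now \eqref{eq:diff} yields \eqref{eq:ode}. Finally, \eqref{eq:PJ} and \eqref{eq:ode} give
\[
 a^2\Bigl(\frac{J-1}a\Bigr)'=aJ'-J+1=\frac JE\Bigl(\frac EJ-E-\frac akE'\Bigr)\ge\frac{4J}{nE}\,\cD_y(g^2)\ge0 .\qedhere
\]
\end{proof}

For a subsolution we have no Euler equation with which to compute $E'(0)$. The following uniform estimate replaces it.

\begin{corollary}\label{cor:initial}
Let $y$ satisfy \eqref{eq:center}, and put $\gamma=\min\{2,p/2\}>1$. There is a constant $C$, depending only on $n$, such that
\[
 E(a)\le W(1-4ka+Ca^\gamma)\qquad(a>0).
\]
\end{corollary}

\begin{proof}
The function $\bar z=2z/\int z\,d\nu$ satisfies $\bar z\le z$ and $\int\bar z\,d\nu=2$. By Lemma~\ref{lem:reverse}, $\|\bar z\|_{L^\gamma(\nu)}\le8$. Since $(1+t)^{-n}\le1-nt+C(n)t^\gamma$ for all $t\ge0$, we get
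\[
 P(a)\le W\int(1+a\bar z)^{-n}\,d\nu\le W(1-2na+Ca^\gamma).
\]
By \eqref{eq:ode}, $(a^kE)'\le ka^{k-1}P$. Integrate from $0$ to $a$, and note that $2nk/(k+1)=4k$.
\end{proof}

\section{Concentration and the mass bound}\label{sec:concentration}

\begin{lemma}\label{lem:concentration}
For every $y\in G$ and $a>0$,
\[
 \frac{J(a)-1}a\le4\Bigl(\frac{W_0}{s_n}\Bigr)^{2/n}.
\]
\end{lemma}

\begin{proof}
Fix a rational $t\in(0,f(y))$ and put $\Gamma(s)=t^n(1+tf(y)s^2)^{-n}$. On $\{f>t\}$ we have
\[
 v_a^p=\Bigl(\frac f{1+af(y)f\rho^2}\Bigr)^n\ge\Gamma(\sqrt a\,\rho).
\]
As $\Gamma$ decreases to zero, Fubini's theorem gives
\[
 a^{n/2}P(a)\ge\int_0^\infty|\Gamma'(s)|\;a^{n/2}\mu\bigl(\{f>t\}\cap\{\rho\le s/\sqrt a\}\bigr)\,ds .
\]
By Fatou's lemma and the definition of $G$, the lower limit as $a\to\infty$ is at least
\[
 \int_0^\infty|\Gamma'(s)|\,\omega_ns^n\,ds=\int_{\R^n}\Gamma(|x|)\,dx=\Bigl(\frac t{f(y)}\Bigr)^{n/2}\frac{s_n}{2^n}.
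\]
The last integral is evaluated by stereographic projection. Letting $t\uparrow f(y)$, we get $\liminf a^{n/2}P(a)\ge2^{-n}s_n$. By \eqref{eq:PJ}, $J\le(W_0/P)^{2/n}$, so $\limsup_{a\to\infty}J(a)/a\le4(W_0/s_n)^{2/n}$. The monotonicity in Proposition~\ref{prop:monotone} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:analytic} for $n\ge3$]
For $0<\varepsilon<1$, take a subsolution from Proposition~\ref{prop:sub} and a center as in \eqref{eq:center}. Corollary~\ref{cor:initial} and Lemma~\ref{lem:concentration} give, for every $a>0$,
\[
 4\Bigl(\frac{W_0}{s_n}\Bigr)^{2/n}\ge\frac{\bigl((1+\varepsilon)(1-4ka+Ca^\gamma)\bigr)^{-1/k}-1}a .
\]
Neither the subsolution nor the center occurs in this inequality. Let first $\varepsilon\downarrow0$ and then $a\downarrow0$. The right side tends to $4$, so $m\ge W_0\ge s_n$.

Suppose now that $m=s_n$. Then $W_0=m$, and $v=1$ is a subsolution of weight $W_0$. For this subsolution, $\nu=\mu/m$, $z_y=\rho_y^2$, $J(0)=1$ and $E'(0)=-2k\int\rho_y^2\,d\mu$. Thus, for all $y\in G$ and $a>0$,
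\[
 2\int z_y\,d\nu=J'(0)\le\frac{J(a)-1}a\le4 .
\]
By \eqref{eq:mean}, the left side equals $4$ for almost every $y$. For such $y$ the function $(J(a)-1)/a$ is constant. Proposition~\ref{prop:monotone} then shows that $\cD_y$ vanishes on $g_1^2=\rho_y^2(1+\rho_y^2)^{-n}$.

The function $\min\{1,\rho_y^2/\varepsilon^2\}$ is at most a multiple of $g_1^2$ on $K$. By positivity, $\cD_y$ vanishes on it as well. Since $\mu$ has no atoms,
\[
 0\le\cD_y(1)=\cD_y\bigl((1-\rho_y^2/\varepsilon^2)_+\bigr)\le C'\mu\{\rho_y\le\varepsilon\}\longrightarrow0\qquad(\varepsilon\downarrow0).\qedhere
\]
\end{proof}

This proves the inequality in Proposition~\ref{prop:mass}. By Lemma~\ref{lem:reduction}, \eqref{eq:main} holds for all $n$ and $\kappa$.

\section{Equality and rigidity}\label{sec:rigidity}

\subsection{Recognition of the round sphere}\label{sub:sphere}
We complete the proof of Proposition~\ref{prop:mass}. Assume \eqref{eq:normal} and $m=s_n$. By Proposition~\ref{prop:analytic}, $K$ is compact and the set $K_0=\{y\in K:\cD_y(1)=0\}$ has full measure. In particular, $K_0$ is dense in $K$.

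Let $y\in K_0$. By \eqref{eq:square} and Proposition~\ref{prop:radial}, $\cR_y(1)=0$ and $N=hw_y$ almost everywhere. A positive functional which vanishes on the constants vanishes on all of $\Lip(K)$. Put $e_y=1-w_y$. Substituting $N=hw_y$ in \eqref{eq:N} and \eqref{eq:R}, we obtain
\begin{equation}\label{eq:eigen}
 |De_y|^2=1-e_y^2,\qquad\int\ip{De_y}{Dg}\,d\mu=n\int e_yg\,d\mu\quad(g\in\Lip(K)).
\end{equation}
The choice $g=e_y$ gives $\int e_y^2\,d\mu=m/(n+1)$.

Let $\mathcal E$ be the space of all $\psi\in\Lip(K)$ with $\int\ip{D\psi}{Dg}\,d\mu=n\int\psi g\,d\mu$ for every $g\in\Lip(K)$. The next lemma is an analogue of the Funk--Hecke formula. The embedding derived from it parallels the embedding of compact harmonic manifolds by eigenfunctions \cite[Chapter~6]{Bes}.

\begin{lemma}\label{lem:kernel}
For $\psi\in\mathcal E$ and $y\in K$ we have $\displaystyle\psi(y)=\frac{n+1}m\int\psi\,e_y\,d\mu$.
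\end{lemma}

\begin{proof}
By continuity we may assume $y\in K_0$. Put $e=e_y\in\mathcal E$. The formula holds for $\psi=e$. Subtracting a multiple of $e$, we may thus assume $\int\psi e\,d\mu=0$, and we must show that $\psi(y)=0$.

Let $M_j=\int\psi e^j\,d\mu$. Then $M_1=0$, and the test function $1$ gives $M_0=0$. For $j\ge2$, the equation for $\psi$ and \eqref{eq:eigen} give
\begin{align*}
 nM_j=\int\ip{D\psi}{D(e^j)}\,d\mu
 &=j\int\ip{De}{D(\psi e^{j-1})}\,d\mu-j(j-1)\int\psi e^{j-2}|De|^2\,d\mu\\
 &=jnM_j-j(j-1)(M_{j-2}-M_j).
\end{align*}
So $(n+j)M_j=jM_{j-2}$, and all $M_j$ vanish. By polynomial approximation, $\int\psi\,(\varepsilon-w_y)_+\,d\mu=0$ for every $\varepsilon>0$. Since $\psi$ is continuous and $y\in\spt\mu$, this forces $\psi(y)=0$.
\end{proof}

Let $\psi_1,\dots,\psi_l\in\mathcal E$ be orthonormal in $L^2(\mu)$. Lemma~\ref{lem:kernel} and Bessel's inequality give $\sum_i\psi_i(y)^2\le(n+1)/m$ for $y\in K_0$. Integration shows that $l\le n+1$, so $\dim\mathcal E\le n+1$.

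By continuity, $e_x\in\mathcal E$ for all $x\in K$. Define $\Theta:K\to\mathcal E$ by $\Theta(x)=\sqrt{(n+1)/m}\;e_x$. Lemma~\ref{lem:kernel} gives $\ip{\Theta(x)}{\Theta(y)}_{L^2}=1-w(x,y)$, that is,
\[
 \|\Theta(x)\|_2=1,\qquad\|\Theta(x)-\Theta(y)\|_2=\rho(x,y).
\]
Hence $(K,\rho)$ embeds isometrically in the unit sphere of $\R^{n+1}$ with its chordal distance.

Let $R\le\varpi/2$ satisfy $\sn R=1$; it exists because $\kappa\le1$. By \eqref{eq:cosine}, $\partial\BB(R)$ with the function $2\sn(d/2)$ is that same chordal unit sphere. Therefore $(K,d)$ embeds isometrically in $\partial\BB(R)$. The image of $A$ is an integral $n$-cycle of mass $s_n$ in this sphere, whose area is $s_n$. By the constancy theorem it equals $\pm\partial\cur{\BB(R)}$. In particular the embedding is onto. Its inverse, composed with a reflection if necessary, is the map $\iota$ of Proposition~\ref{prop:mass}. \qed

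\subsection{From the sphere to the ball}

\begin{lemma}\label{lem:ball}
If $R<\varpi/2$, every isometric embedding $\iota:\partial\BB(R)\to Y$ extends to an isometric embedding of $\BB(R)$.
\end{lemma}

\begin{proof}
Write $x^*$ for the point of $\partial\BB(R)$ opposite to $x$. Fix $x_0\in\partial\BB(R)$, and let $o$ be the midpoint of $\iota(x_0)$ and $\iota(x_0^*)$. Each triangle $x_0,x_0^*,x$ has perimeter at most $2\pi\sn R<2\varpi$, so comparison gives $d(o,\iota(x))\le R$ for all $x\in\partial\BB(R)$. Since $d(\iota(x),\iota(x^*))=2R$, equality holds for all $x$.

Extend $\iota$ by sending the radius to $x$ isometrically onto $[o,\iota(x)]$. The triangles $o,\iota(x),\iota(x')$ have perimeter at most $4R<2\varpi$, and comparison shows that the extension is $1$-Lipschitz. Any two points of $\BB(R)$ lie on a minimizing segment with endpoints in $\partial\BB(R)$. The distance of these endpoints is preserved, hence so is the distance of the two points.
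\end{proof}

\subsection{Extremal cycles}\label{sub:extremal}
Let $A$ be a cycle of mass $s_n\sn(R)^n$, with $0<R\le\varpi/2$, and suppose that $V(A)\ge\Phi(\M(A))$. For a cycle $B$ of smaller mass, \eqref{eq:main} gives
\[
 V(A-B)\ge V(A)-V(B)\ge\Phi(\M(A))-\Phi(\M(B)).
\]
By Lemma~\ref{lem:linear}, $\hh(A)\le\ct(R)$. So equality holds in Proposition~\ref{prop:mass} for $h=\ct(R)$, and $A$ is an isometric copy of $\partial\cur{\BB(R)}$.

For $R=\varpi/2$, this shows that one of the two alternatives in Theorem~\ref{thm:critical} holds. For $R<\varpi/2$, Lemma~\ref{lem:ball} shows that equality in \eqref{eq:main} forces $A$ to have the form stated in Theorem~\ref{thm:rigidity}.

This also completes the proof of Theorem~\ref{thm:main}. If \eqref{eq:main} is strict, the required filling exists by the definition of $V$. If it is an equality and $A\neq0$, the embedded ball is such a filling.

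\subsection{Model balls are minimal}
Let $A=\iota_\#\partial\cur{\BB(R)}$ be as in Theorem~\ref{thm:rigidity}, or as in the second alternative of Theorem~\ref{thm:critical}, where $R=\varpi/2$. Let $B$ be a filling of $A$. We show that $\M(B)\ge\vol\BB(R)$.

For $\kappa\le0$, the nearest point projection onto the convex set $\iota(\BB(R))$ is $1$-Lipschitz. By the constancy theorem it maps $B$ to $\iota_\#\cur{\BB(R)}$, and the claim follows.

For $\kappa>0$, rescale so that $\kappa=1$. If $R<\pi/2$, glue $S^{n+1}$ to $Y$ along $\BB(R)$. If $R=\pi/2$, glue a closed hemisphere to $Y$ along its equator. In both cases the gluing locus is complete and $\pi$-convex in each piece. By Reshetnyak's gluing theorem \cite[II.11.1]{BH}, the result is a complete $\CAT(1)$ space $Y'$. The set $\Omega=Y'\setminus Y$ is an open spherical ball of radius $\pi-R$.

Orient $\Omega$ so that $T=B+\cur\Omega$ is an $(n+1)$-cycle. Stretching $\Omega$ radially over the sphere and collapsing $Y$ to a point defines a Lipschitz map $Y'\to S^{n+1}$, which sends $T$ to $\pm\cur{S^{n+1}}$. So $T$ has no filling in $Y'$. By Theorem~\ref{thm:main} in dimension $n+1$,
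\[
 s_{n+1}\le\M(T)\le\M(B)+\vol\Omega=\M(B)+s_{n+1}-\vol\BB(R).
\]
This proves the claim. Theorem~\ref{thm:rigidity} follows, and the two alternatives of Theorem~\ref{thm:critical} exclude each other.

Finally, let $R=\pi/2$ and $\M(B)=s_{n+1}/2$. Then $\M(T)=s_{n+1}$ and $V(T)=\infty$. By Subsection~\ref{sub:extremal} in dimension $n+1$, we have $T=j_\#\cur{S^{n+1}}$ for an isometric embedding $j:S^{n+1}\to Y'$. Its image contains $\overline\Omega$. The preimage $j^{-1}(\overline\Omega)$ is isometric to a hemisphere, and hence is one. So $B=T-\cur\Omega$ is the image under $j$ of the opposite hemisphere. This completes the proof of Theorem~\ref{thm:critical}. \qed

\begin{thebibliography}{99}\small

\bibitem{ADNR} M.~Agnoletto, M.~F.~Da Silva, S.~Nardulli, R.~Resende, \emph{The generalized Cartan--Hadamard conjecture}, arXiv:2610.37817.

\bibitem{Alm} F.~Almgren, \emph{Optimal isoperimetric inequalities}, Indiana Univ. Math. J. 35 (1986), 451--547.

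\bibitem{AK} L.~Ambrosio, B.~Kirchheim, \emph{Currents in metric spaces}, Acta Math. 185 (2000), 1--80.

\bibitem{Bes} A.~L.~Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem{BDP} P.~Bonicatto, G.~Del Nin, E.~Pasqualetto, \emph{Decomposition of integral metric currents}, J. Funct. Anal. 282 (2022), 109378.

\bibitem{BB} H.~Brezis, F.~E.~Browder, \emph{A general principle on ordered sets in nonlinear functional analysis}, Adv. Math. 21 (1976), 355--364.

\bibitem{BH} M.~R.~Bridson, A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CM} J.~S.~Case, D.~Mengesha, \emph{The sharp $L^2$-Michael--Simon inequality}, arXiv:2610.12309.

\bibitem{ChMa} H.~Chen, L.~Ma, \emph{Logarithmic Sobolev and exponential inequalities for submanifolds in Cartan--Hadamard manifolds}, arXiv:2611.01610.

\bibitem{CGW} S.~Chen, M.~Ghomi, P.~Wang, \emph{The isoperimetric inequality and CMC hypersurfaces in Cartan--Hadamard manifolds}, arXiv:2609.20517.

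\bibitem{Cro} C.~B.~Croke, \emph{A sharp four dimensional isoperimetric inequality}, Comment. Math. Helv. 59 (1984), 187--192.

\bibitem{Eke} I.~Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. 47 (1974), 324--353.

\bibitem{Gro} M.~Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983), 1--147.

\bibitem{Kir} B.~Kirchheim, \emph{Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. 121 (1994), 113--123.

\bibitem{Kle} B.~Kleiner, \emph{An isoperimetric comparison theorem}, Invent. Math. 108 (1992), 37--47.

\bibitem{KK} B.~Kloeckner, G.~Kuperberg, \emph{The Cartan--Hadamard conjecture and the Little Prince}, Rev. Mat. Iberoam. 35 (2019), 1195--1258.

\bibitem{Lyt} A.~Lytchak, \emph{Euclidean filling inequalities in CAT(0) spaces}, arXiv:2611.13159.

\bibitem{MJ} F.~Morgan, D.~L.~Johnson, \emph{Some sharp isoperimetric theorems for Riemannian manifolds}, Indiana Univ. Math. J. 49 (2000), 1017--1041.

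\bibitem{OAI} OpenAI, \emph{Sharp integral fillings in CAT(0) spaces}, preprint, 2026, github.com/openai/math.

\bibitem{OAI2} OpenAI, \emph{Generalized Cartan--Hadamard isoperimetry and Euclidean equality rigidity}, preprint, 2026, github.com/openai/math.

\bibitem{Res} Yu.~G.~Reshetnyak, \emph{Non-expansive maps in a space of curvature no greater than $K$}, Sibirsk. Mat. Zh. 9 (1968), 918--927.

\bibitem{Sch} F.~Schulze, \emph{Optimal isoperimetric inequalities for surfaces in any codimension in Cartan--Hadamard manifolds}, Geom. Funct. Anal. 30 (2020), 255--288.

\bibitem{Stu} K.-T.~Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003), 357--390.

\bibitem{Wen} S.~Wenger, \emph{Isoperimetric inequalities of Euclidean type in metric spaces}, Geom. Funct. Anal. 15 (2005), 534--554.

\end{thebibliography}
\end{document}
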